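\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\M{\mathcal M}
\def\F{\mathcal F}
\def\eps{\varepsilon}
\def\negl{\mathrm{negl}}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Poisson statistics for saddle connections]{Poisson statistics for saddle connections on almost every translation surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on almost every translation surface of genus at least two, the lengths of saddle connections have Poisson local statistics. In particular their normalized gaps are exponentially distributed. The same holds for cylinders. This is a higher genus analogue of the Berry--Tabor conjecture for flat tori. We deduce that the holonomy vectors of a random surface, seen from a distant point, converge to a planar Poisson process. We also deduce that the gap distribution of slopes becomes exponential when the vectors are confined to a thin shell. The genus is fixed throughout. The proof orders saddle connections by their size in homology and builds a martingale from deformations that stretch one of them without disturbing the smaller ones.
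\end{abstract}
\maketitle

\section{Introduction}

How random are the saddle connections of a translation surface? A \emph{translation surface} $X$ is a compact Riemann surface together with a non-zero holomorphic 1-form $\omega$. A \emph{saddle connection} $\gamma$ is a straight segment of the flat metric that begins and ends at zeros of $\omega$ and meets no zero in between. Its \emph{holonomy vector} is $v_\gamma=\int_\gamma\omega\in\R^2$. We write $\Lambda_X$ for the set of these vectors, without multiplicity. Everything below also holds, with the same proofs, for the set of holonomy vectors of cylinders.

Let $\M$ be a component of a stratum of area one surfaces, with its Masur--Veech probability measure $\mu$. There is a constant $c>0$ such that, for almost every $X$, the disc of radius $R$ contains asymptotically $c\pi R^2$ points of $\Lambda_X$ \cite{Ve,EsM}. Choose one vector from each pair $\pm v$, list these by increasing length, and put
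$$q_n=\frac{c\pi}{2}|v_n|^2 .$$
This sequence has mean spacing one. We call the numbers $q_{n+1}-q_n$ the \emph{normalized length gaps}.

\subsection{Motivations for Poisson statistics}
Independent random points have exponentially distributed gaps, and Athreya \cite{At} proposed testing $\Lambda_X$ against this model. For the slopes of all vectors up to a given length, the test has failed in every computed example. Sanchez \cite{Sa} made the first such computation for non-lattice surfaces, the doubled slit tori, and found a quadratic tail. Fu and Sanchez \cite{FS} recover the exponential law by letting the genus tend to infinity. We show that Poisson statistics are already present in each genus $g\ge2$.

A second motivation comes from genus one. The squared lengths of the vectors of a lattice are, up to scale, the Laplace eigenvalues of the dual torus. Berry and Tabor \cite{BT} predicted Poisson statistics for them when the torus is generic. Their pair correlation is known \cite{Sar,EMMo}, but to our knowledge the exponential law has not been proved for any two-dimensional flat torus.

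\subsection{Main results}

\begin{thm}\label{lengths}
Let $\M$ be a component of a stratum in genus at least two. For almost every $X\in\M$, every $k\ge1$ and all intervals $J_1,\dots,J_k\subset[0,\infty)$,
$$\lim_{N\to\infty}\frac{\#\{n\le N: q_{n+i}-q_{n+i-1}\in J_i\text{ for }1\le i\le k\}}{N}=\prod_{i=1}^k\int_{J_i}e^{-x}\,dx .$$
\end{thm}

We work in greater generality. Let $\M$ be any $SL_2(\R)$-orbit closure, with its affine probability measure $\mu$ \cite{EM,EMM} and Siegel--Veech constant $c$. Let $1=\lambda_1>\lambda_2\ge\dots\ge\lambda_r$ be the non-negative Lyapunov exponents on the absolute part of its tangent bundle, where $r$ is the rank. We assume from now on that
\begin{equation}\tag{S}
r\ge2\quad\text{and}\quad\lambda_2>\lambda_3,\qquad\text{where $\lambda_3=0$ if $r=2$.}
\end{equation}
This holds for all components of strata in genus at least two \cite{AV}, and for all orbit closures of rank two \cite{Fi}. Theorem \ref{lengths} is true under (S). It comes from the following statement, which also records directions.

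\begin{thm}\label{main}
Let $Q:\R^2\setminus\{0\}\to(0,\infty)$ be smooth and homogeneous of degree two, and let $I$ be an open arc of directions of length at most $\pi$. For almost every $X\in\M$ the following holds. If $u$ is uniformly distributed in $[0,U]$, then as $U\to\infty$
$$\{(Q(v)-u,\arg v):v\in\Lambda_X,\ \arg v\in I\}$$
converges in distribution to the Poisson process on $\R\times I$ with intensity $c\,dq\,d\varsigma(\theta)$, where $d\varsigma=d\theta/2Q(\cos\theta,\sin\theta)$.
\end{thm}

Here $dq\,d\varsigma$ is Lebesgue measure on the plane in the coordinates $(Q,\arg)$. We give three consequences.

\begin{thm}\label{plane}
Let $X$ have law $\mu$. As $|z|\to\infty$, the set $\Lambda_X-z$ converges in distribution to the Poisson process of intensity $c$ in $\R^2$.
\end{thm}

\begin{thm}\label{slopes}
Let $\Delta=\Delta(R)$ satisfy $\Delta/R\to0$ and $R\Delta\to\infty$. Let $s_1\le\dots\le s_N$ be the slopes of the vectors $(x,y)\in\Lambda_X$ with $R<x\le R+\Delta$ and $0\le y\le x$. For every interval $J\subset[0,\infty)$,
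$$\frac{\#\{i:cR\Delta\,(s_{i+1}-s_i)\in J\}}{N}\longrightarrow\int_Je^{-x}\,dx$$
in probability with respect to $\mu$ as $R\to\infty$.
\end{thm}

\begin{cor}\label{holes}
For almost every $X$, the set $\Lambda_X$ misses arbitrarily large discs. More generally, for every finite subset $P$ of an open disc $B$, there are translates of $\Lambda_X$ whose intersection with $B$ is an arbitrarily small perturbation of $P$.
\end{cor}

Weiss asked when $\Lambda_X$ is relatively dense or uniformly discrete \cite{Ad,Wu}. By the corollary, it is almost surely neither.

Some hypothesis like (S) is needed. The holonomy vectors of a doubled slit torus lie in three translates of a lattice, so Theorem \ref{plane} and Corollary \ref{holes} fail for these surfaces. We do not know whether Theorem \ref{lengths} holds in rank one.

\subsection{Why higher genus is different}
Under (S) a surface has deformations transverse to its $SL_2(\R)$-orbit. The rate at which they move $v_\gamma$ is a norm of the homology class of $\gamma$, which we call its \emph{size}. Saddle connections of length about $L$ have size $L^{\lambda_2+o(1)}$, but the $o(1)$ fluctuates. As a result, two of them typically have sizes of different orders of magnitude.

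A suitable deformation therefore randomizes the length of one saddle connection while those of smaller size stay in place. If we reveal the digits of the periods of $X$ one after another, the lengths are revealed in order of size, and each is uniformly distributed given the earlier ones. This is the situation of Watanabe's martingale characterization of the Poisson process \cite{Wa}. Azuma's inequality then gives a statement about almost every surface.

\subsection{Some history of gap distributions}
Athreya and Chaika \cite{AC} proved that the gap distribution of directions exists for almost every surface. For lattice surfaces it has a quadratic tail \cite{KSW}. The Poisson limits of Masur--Rafi--Randecker \cite{MRR} and Fu--Sanchez \cite{FS} concern large genus. In fixed genus, Chaika and Robertson \cite{CR,Ro} showed that the lengths typically equidistribute modulo one, and Burrin and Fairchild \cite{BF} obtained an averaged planar pair correlation for lattice surfaces. Sinai \cite{Si} and Major \cite{Ma} proved Poisson laws for lattice points near random curves. Their randomness is infinite dimensional, while ours has finitely many parameters.

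We borrow several ideas. The second moment computation uses the pair measure of Athreya--Cheung--Masur \cite{ACM}, and uses the spectral gap as in \cite{NRW}. Pairs of lengths are separated by the $SL_2(\R)$-action, as in \cite{Sar,CR}. The fluctuations of the size are the subject of the central limit theorem of Al-Saqban and Forni \cite{AF}. We need a bound at much finer scales and prove it directly.

\subsection{Organization of the paper}
In Section 2 we introduce a transversal and reduce Theorem \ref{main} to a statement at one length scale. In Section 3 we study the homology classes of long saddle connections. In Section 4 we build the martingale and prove the main results. The appendix contains two estimates for pairs of saddle connections.

\section{Setting the stage}

\subsection{On translation surfaces}
Write $G=SL_2(\R)$, let $r_\theta$ be the rotation by $\theta$, and put
$$a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad n_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad h_s=\begin{pmatrix}1&0\\-s&1\end{pmatrix}.$$
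After passing to a finite cover and separating branches, we may treat $\M$ as a manifold. The cone over $\M$ has period charts in $V^2=V\otimes\R^2$, where $V$ is a subspace of real relative cohomology. In a chart $X=(x,y)$, where $x$ and $y$ are the real and imaginary parts of $\omega$. The area is the intersection pairing $\langle x,y\rangle$, and $\mu$ is induced by Lebesgue measure. We identify the spaces $V$ along a $G$-orbit by parallel transport.

The span of $x$ and $y$ has the $G$-invariant complement
$$H(X)=\{\eta\in V:\langle\eta,x\rangle=\langle\eta,y\rangle=0\}.$$
On $V$ we use the norm $\|\eta\|_X=\sup_\gamma|\eta(\gamma)|/|v_\gamma|$, the supremum being over saddle connections. For $\beta\in V^*$ we write $\|\beta\|_X$ for the dual norm of its restriction to $H(X)$. We rely on four known facts.

\begin{enumerate}
\item[(F1)] The norm is continuous in $X$, and $\|\eta\|_{gX}\le\|g\|\|\eta\|_X$. If $X=(x,y)$ and $X'=(x,y')$ are close, then the norms at $a_tX$ and $a_tX'$ are comparable, uniformly in $t\ge0$ \cite{AGY,AG}.
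\item[(F2)] The action on $L^2(\mu)$ has a spectral gap \cite{AG}. Hence \cite{Ra} there is $\kappa_0>0$ with $|\mathrm{Cov}(F_1,F_2\circ a_t)|\ll e^{-\kappa_0|t|}\prod_i(\|F_i\|_2+\|\partial_\theta F_i\|_2)$.
\item[(F3)] The function $\#(\Lambda_X\cap B(0,1))$ is in $L^2(\mu)$ \cite{ACM,Bo}. Covering $B(0,R)$ by images of $B(0,1)$ under $G$ shows that $\#(\Lambda_X\cap B(0,R))$ has $L^2$ norm $O(R^2)$ for $R\ge1$.
\item[(F4)] We have $\lambda:=\lambda_2<1$ \cite{Fo}. The exponents of $a_t$ on $H^*$ are $\pm\lambda_2,\dots,\pm\lambda_r$, together with zeros coming from relative cohomology. The covectors $\langle\cdot,\eta\rangle$, $\eta\in H$, form an invariant symplectic subbundle that carries all the non-zero exponents.
\end{enumerate}

By (S), the extreme exponents $\pm\lambda$ on $H^*$ are simple. Define
\begin{align*}
E(Z)&=\{\beta\in H^*:\textstyle\limsup_{t\to\infty} t^{-1}\log\|\beta\|_{a_{-t}Z}\le-\lambda\},\\
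W(Z)&=\{\beta\in H^*:\textstyle\limsup_{t\to\infty} t^{-1}\log\|\beta\|_{a_{t}Z}<\lambda\}.
\end{align*}
By Oseledets' theorem, almost everywhere $E$ is a line and $W$ is a complementary hyperplane. Both are invariant under $a_t$. Moreover $E$ is invariant under $n_s$, and $W$ under $h_s$.

For $v=e^tr_\theta e_1$ put $k_v=r_\theta a_t$ and $E_X(v)=E(k_v^{-1}X)$. This depends only on the line $\R v$, and $E_{gX}(gv)=E_X(v)$. The lines $E_X(e_1)$ and $E_X(e_2)$ are the Oseledets lines of exponents $\lambda$ and $-\lambda$, so they have non-zero symplectic pairing. By Fubini's theorem,
\begin{equation}\label{distinct}
E_X(v)\ne E_X(v')\quad\text{for almost every }(X,v,v').
\end{equation}

\subsection{From saddle connections to a transversal}
A \emph{class} on $X$ is a functional $\gamma\in V^*$ given by an oriented saddle connection of $X$. On almost every $X$ distinct classes have distinct holonomy vectors, so the classes are in bijection with $\Lambda_X$. Saddle connections survive small deformations, so the pairs $(X,\gamma)$ form a manifold locally homeomorphic to $\M$. Our transversal is
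$$\Omega=\{(Y,\gamma):v_\gamma=e_1\}.$$
A class $\gamma$ on $X$ determines the point $Y_\gamma=(k_{v_\gamma}^{-1}X,\gamma)$ of $\Omega$. The lift of $\mu$ to the space of pairs is $G$-invariant. Hence there is an $n_s$-invariant measure $m$ on $\Omega$ with
\begin{equation}\label{SV}
\int\sum_\gamma f(v_\gamma)\phi(Y_\gamma)\,d\mu=\int_{\R^2}f\,dv\int_\Omega\phi\,dm .
\end{equation}
For $\phi=1$ this is the Siegel--Veech formula, so $m(\Omega)=c$.

If $Y$ has law $m/c$ and $(s,t)$ is uniform in the unit square, then the law of the surface $h_sa_tY$ is absolutely continuous with respect to $\mu$. Replacing $X$ by $gX$ replaces $Y_\gamma$ by $n_sY_\gamma$, where $|s|\le\|g\|^2/|v_\gamma|^2$.

\subsection{Reducing to one scale}
Let $T\to\infty$ through the integers, and put
$$L=e^T,\qquad \ell=(\log T)^2,\qquad M=e^\ell .$$
We write $q_\gamma=Q(v_\gamma)$ and $\theta_\gamma=\arg v_\gamma$. The letter $\kappa$ denotes small positive constants.

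A random variable is \emph{negligible}, written $\negl$, if its $L^1$ norm is $O(T^{-n})$ for every $n$, uniformly in any auxiliary parameters. For example $M^{-\kappa}$ is negligible. A sum of $O(T)$ negligible terms tends to zero almost surely.

Fix $0<u_0<u_1$, and let $\av$ denote the average over $u\in[u_0L^2,u_1L^2]$. Fix $w\in C_c^\infty(\R\times I)$ with $0\le w\le1$, and put $\bar w=\int w\,dq\,d\varsigma$. Convergence of point processes is determined by countably many Laplace functionals. So Theorem \ref{main} follows once we show that, for each such choice and almost every $X$,
\begin{equation}\label{goal}
\av\prod_\gamma\bigl(1-w(q_\gamma-u,\theta_\gamma)\bigr)\longrightarrow e^{-c\bar w}.
\end{equation}

Call $\phi:\Omega\to[0,1]$ \emph{admissible} if $|\phi(n_sY)-\phi(Y)|\le|s|L^2/M$ for all $s$ and $Y$. For $B\subset\Omega$, let $\phi_B(Y)$ be the proportion of $|s|\le M/L^2$ for which $n_sY\in B$. This function is admissible and has integral $m(B)$. The next lemma is proved in the appendix.

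\begin{lem}\label{variance}
Let $u\asymp L^2$ and $1\le R\le M$. Let $k(q,\theta)\ge0$ be smooth and supported in $|q|\ll R$, with $|k|,|\partial_\theta k|\ll1/R$. For admissible $\phi$, the sum $\sum_\gamma k(q_\gamma-u,\theta_\gamma)\phi(Y_\gamma)$ has mean $\int k\,dq\,d\varsigma\int\phi\,dm$ and variance $O(R^{-1}+M^{-\kappa})$.
\end{lem}

Taking $R=M$ and averaging over $u$ gives
\begin{equation}\label{count}
L^{-2}\sum_{|v_\gamma|\asymp L}\phi(Y_\gamma)\ll\int\phi\,dm+\negl .
\end{equation}
Let $N_R=\#\{\gamma:|q_\gamma-u|\le R\}$. Taking $R=1$ in the lemma and summing gives
\begin{equation}\label{NR}
\|N_R\|_2\ll R\qquad(1\le R\ll M).
\end{equation}

\section{Homology classes of long saddle connections}

\subsection{Regular classes}
The \emph{size} of $(Y,\gamma)\in\Omega$ is $S=\|\gamma\|_{a_TY}$. It is at most $L$. If $\gamma$ is a class on $X$ with $|v_\gamma|\asymp L$, then $X$ and $a_TY_\gamma$ differ by a bounded element of $G$, so $S(Y_\gamma)\asymp\|\gamma\|_X$.

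Given a compact set $\mathcal K\subset\Omega$ and constants $K,\delta>0$, let $\mathcal R$ be the set of $(Y,\gamma)\in\mathcal K$ such that
\begin{equation}\label{regular}
S\ge L^\delta\quad\text{and}\quad\|\eta\|_Y\le K|\eta(\gamma)|+L^{-\delta}S\|\eta\|_{a_TY}\quad\text{for all }\eta\in H(Y).
\end{equation}
A class $\gamma$ on $X$ is \emph{regular} if $|v_\gamma|\asymp L$ and $Y_\gamma\in\mathcal R$. The second inequality says that a deformation which barely moves $\gamma$ also barely moves $Y_\gamma$.

The parameters $\mathcal K,K,\delta$ never depend on $T$, and we allow them to weaken a bounded number of times. Replacing $Y$ by $n_sY$ with $|s|\le M/L^2$ changes the norms at $a_TY$ by a factor of at most $2M$. So it preserves regularity, and so does replacing $X$ by $gX$ with $g$ bounded.

\begin{prop}\label{mostregular}
For every $\eps>0$ there are parameters such that $m(\Omega\setminus\mathcal R)<\eps$ for all large $T$.
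\end{prop}

\begin{proof}
We first show that on almost every $Z=(x,y)$ no class $\gamma$ restricts to an element of $W(Z)$. Let $\widetilde W\subset V^*$ consist of the covectors whose norm in $V^*$ has upper growth rate less than $\lambda$ along $a_tZ$. By (F1), $\widetilde W$ is locally constant when $y$ varies and $x$ is fixed. We have
$$\gamma=x(\gamma)\langle\cdot,y\rangle-y(\gamma)\langle\cdot,x\rangle+\gamma_0,$$
where $\gamma_0$ vanishes on $x,y$ and agrees with $\gamma$ on $H$. The covector $\langle\cdot,x\rangle$ has exponent $-1$. So, almost everywhere, $\gamma|_H\in W$ if and only if $\gamma-x(\gamma)\langle\cdot,y\rangle\in\widetilde W$.

Fix $x$ with $x(\gamma)\ne0$. The last condition is affine in $y$, which ranges over the hyperplane $\langle x,y\rangle=1$. If it held on a set of positive measure, then $\widetilde W$ would contain $\langle\cdot,\eta\rangle$ for all $\eta\in H$. By (F4) it would contain $E$, which is false. The claim follows from Fubini's theorem.

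We pass to $\Omega$ through the surfaces $h_sa_tY$. For $m$-almost every $(Y,\gamma)$ we get $H^*=\R\gamma\oplus W(Y)$ and $S=L^{\lambda+o(1)}$, while norms on $W(Y)$ grow by at most $L^{\lambda_3+o(1)}$ from $Y$ to $a_TY$. Now $\|\eta\|_Y$ is the supremum of $|\beta(\eta)|$ over unit covectors $\beta$. Decomposing $\beta$ along $\R\gamma\oplus W(Y)$ gives \eqref{regular} for any $\delta<\lambda-\lambda_3$, some $K=K(Y)$, and all large $T$. It remains to take $K$ and $\mathcal K$ large.
\end{proof}

\subsection{Sizes do not concentrate}

\begin{prop}\label{sizes}
If $J_T\subset\R$ is a union of $T^{o(1)}$ unit intervals, then $m\{\log S\in J_T\}\to0$.
\end{prop}

\begin{proof}
Let $\Psi_t(Z)$ be the logarithm of the norm of the identity map from $(H^*,\|\cdot\|_Z)$ to $(H^*,\|\cdot\|_{a_tZ})$. By the previous proof, $\log S(Y)-\Psi_T(h_sa_tY)$ is almost surely bounded in $T$. So it suffices to show $\mu\{\Psi_T\in J_T\}\to0$.

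Let $\sigma_t(Z)=\log(\|\beta\|_{a_tZ}/\|\beta\|_Z)$ for $0\ne\beta\in E(Z)$. This is an additive cocycle. Since $H^*=E\oplus W$ and $W$ grows more slowly, $\sigma_t\le\Psi_t\le\sigma_t+C$ for all $t\ge0$, with $C=C(Z)$ finite almost everywhere. Hence
\begin{equation}\label{additive}
|\Psi_{s+t}(Z)-\Psi_s(Z)-\Psi_t(a_sZ)|\le C(Z)+C(a_sZ).
\end{equation}

\textbf{(Step 1: The laws of $\Psi_t$, $t\in\mathbb N$, are not tight after centering.)}
Suppose they are. Then the partial sums of $\sigma_1(Z)-\sigma_1(Z')$ on $\M\times\M$ are tight. By Schmidt's theorem \cite{Sc}, a stationary sequence with tight partial sums is a coboundary. Let $U_2(Z,Z')$ be the transfer function. The sum $U_2(Z,Z')+U_2(Z',Z'')+U_2(Z'',Z)$ is invariant, hence constant by mixing. So $U_2$ is a function of $Z$ plus a function of $Z'$, and $\sigma_1$ is cohomologous to a constant, which must be $\lambda$. Since $a_1$ is ergodic, we get $\sigma_t=\lambda t+U\circ a_t-U$ for all $t$, with $U$ measurable.

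Let $\beta(Z)\in E(Z)$ have norm $e^{U(Z)}$. It is defined up to sign, and $\beta(Z)=\pm e^{\lambda t}\beta(a_tZ)$. Write $\beta(n_sZ)=\pm c_s(Z)\beta(Z)$ with $c_s>0$. Then $c_s(Z)=c_{se^{2t}}(a_tZ)$, and $c_s\to1$ in measure as $s\to0$. Hence $c_s=1$.

So $\beta(gX)$ depends only on $v=g^{-1}e_1$. It defines a function $\beta_X(v)\in E_X(v)$, homogeneous of degree $\lambda$. The absolute value of the pairing of $\beta_X(e_1)$ with $\beta_X(e_2)$ is $a_t$-invariant, so it is a constant $c_0>0$. Therefore, for almost every $X$,
$$|\langle\beta_X(1,s),\beta_X(1,s')\rangle|=c_0|s-s'|^\lambda\quad\text{for almost all }s,s'.$$
Take more than $\dim H$ generic points $s_i$, and a linear relation $\sum c_i\beta_X(1,s_i)=0$. For some fixed choice of signs, $\sum\pm c_i(s-s_i)^\lambda$ vanishes on a set of $s>\max s_i$ of positive measure. This is impossible, because $0<\lambda<1$ and these analytic functions have distinct branch points.

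\textbf{(Step 2: The past and the future are almost independent.)}
Let $\eps>0$. By (F2), averaging over $SO(2)a_tSO(2)$ has norm at most $\eps/2$ on mean zero functions, if $t$ is large. Almost every element of this set has the form $pn^{-1}$, with $p=\pm a_rh_{s'}$ and $n=n_{s''}$. Truncating, we find a compactly supported probability measure $\rho$ on such pairs $(p,n)$ with
$$\Bigl|\iint F(nZ)F'(pZ)\,d\mu\,d\rho-\int F\,d\mu\int F'\,d\mu\Bigr|\le\eps\|F\|_2\|F'\|_2 .$$
By (F1), $n$ changes $\Psi_s(a_{-s}Z)$ by at most a constant $C_\eps$, and $p$ changes $\Psi_t(Z)$ by at most $C_\eps$, uniformly in $s,t\ge0$. This has two consequences.

First, let $J,J'\subset\R$. Let $P$ and $P'$ be the probabilities that $\Psi_s$ and $\Psi_t$ lie within $C_\eps$ of $J$ and $J'$ respectively. Then
\begin{equation}\label{indep}
\mu\{\Psi_s\in J,\ \Psi_t\circ a_s\in J'\}\le PP'+\eps\sqrt{PP'} .
\end{equation}
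Second, by \eqref{additive}, the characteristic functions $\varphi_t$ of $\Psi_t$ satisfy $\varphi_{s+t}(\tau)-\varphi_s(\tau)\varphi_t(\tau)\to0$ as $\tau\to0$, uniformly in $s$ and $t$.

\textbf{(Step 3: The spread grows.)}
Let $\mathcal Q(t,r)=\sup_x\mu\{|\Psi_t-x|\le r\}$. Fix $N$, and test against the Fej\'er kernel at scale $r$. By Step 2, $\mathcal Q(Nt,r)$ is at most a constant times the corresponding quantity for a sum of $N$ independent copies of $\Psi_t$, plus $o(1)$ as $r\to\infty$. The Kolmogorov--Rogozin inequality \cite{Pe} bounds the latter quantity, and gives
$$\mathcal Q(Nt,r)\ll\bigl(N(1-\mathcal Q(t,r))\bigr)^{-1/2}+o(1),$$
uniformly in $t$.

Let $r(t)$ be the least $r$ with $\mathcal Q(t,r)\ge1-\eps$. Applying the last bound with $r=r(t)/2$, we find $N=N(\eps)$ such that
\begin{equation}\label{spread}
\mathcal Q(Nt,100\,r(t))\le\eps\quad\text{whenever $r(t)$ is large.}
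\end{equation}
By Step 1, $r(t)$ is unbounded if $\eps$ is small. Choose $t_0$ with $r(t_0)$ very large in terms of $\eps$, and put $r_k=r(N^kt_0)$. Then $r_{k+1}\ge100r_k$.

\textbf{(Step 4: The mass doubles at most scales.)}
Let $\mathcal L$ be the law of $\Psi_T$. Suppose $s=N^{k+1}t_0\le T$, and put
$$D_k=\{x:\mathcal L(B(x,10r_{k+1}))<2\mathcal L(B(x,r_k))\}.$$
Two points of $D_k$ within $8r_{k+1}$ of each other are within $2r_k$. Otherwise their small balls are disjoint and both lie in each large ball, so the point whose small ball has less mass is not in $D_k$.

Choose an interval of radius $r_{k+1}$ that contains $\Psi_s$ with probability at least $1-\eps$. Cover it by consecutive intervals $J_i$ of length $r_k$, and let $J_i'$ be the $r_k$-neighborhood of the difference set $D_k-J_i$. By \eqref{additive}, outside a set of measure $2\eps$, if $\Psi_T\in D_k$ then $\Psi_s\in J_i$ and $\Psi_{T-s}\circ a_s\in J_i'$ for some $i$.

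The $C_\eps$-neighborhoods of the $J_i$ have bounded overlap. So do those of the $J'_i$, by the separation property of $D_k$. Thus in \eqref{indep} we have $\sum P_i\ll1$ and $\sum P_i'\ll1$, while $P_i\le\eps$ by \eqref{spread}. Summing and using Cauchy--Schwarz gives $\mathcal L(D_k)\ll\eps$, with an absolute constant.

This applies to all $k<n$, where $n\gg_\eps\log T$. Outside a set of $\mathcal L$-measure $O(\eps)$, a point $x$ avoids $D_k$ for at least half of the even $k<n$. For such $x$ we have $\mathcal L(B(x,1))\le2^{-n/4}$, which is a negative power of $T$. Hence $\mathcal L(J_T)\le O(\eps)+o(1)$.
\end{proof}

\subsection{Directions do not concentrate}
Let $d$ be the distance on $\mathbb P(H(X)^*)$ induced by the norm.

\begin{lem}\label{frostman}
There is $\kappa>0$ with the following property. For almost every $X$ and every $\eps>0$ there is a set $\Theta$ of directions, with complement of measure less than $\eps$, such that
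$$|\{\theta\in\Theta:d(E_X(r_\theta e_1),p)\le r\}|\ll_{X,\eps}r^\kappa\quad\text{for all $p$ and $r$.}$$
\end{lem}

\begin{proof}
We use the slope $s$ as a coordinate, in a bounded interval. Note that $E_X(1,s)=E(h_sX)$. Take a compact set $\mathcal K_0$ of measure greater than $0.9$ on which $E$ is continuous. For $Z\in\mathcal K_0$ and an integer $b$, put
$$D_b(Z)=\{s\in[-1,1]:h_sZ\in\mathcal K_0,\ d(E(h_sZ),E(Z))\le1/b\}.$$
By \eqref{distinct}, for almost every $Z$ these compact sets decrease to a null set. So we can fix $b$, and $\mathcal K_1\subset\mathcal K_0$ of measure greater than $0.8$, such that for $Z\in\mathcal K_1$ the $1/b$-neighborhood of $D_b(Z)$ has measure at most $1/16$.

Put $e^{2\tau}=b$ and $Z_k(s)=a_{-k\tau}h_sX$, so that $Z_k(s')=h_{b^k(s'-s)}Z_k(s)$. Let $\Theta$ be the set of $s$ such that, for all $n\ge n_0$, we have $Z_k(s)\in\mathcal K_1$ for at least half of the $k<n$. By Birkhoff's theorem its complement is small when $n_0$ is large.

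It suffices to treat $r=b^{-2n}$ with $n$ large. For $J\subset\{0,\dots,n-1\}$, let $\Sigma_J$ be the set of $s$ such that $d(E(h_sX),p)\le r$ and $Z_k(s)\in\mathcal K_1$ for all $k\in J$. Passing from the norm at $X$ to the norm at $Z_k(s)$ multiplies projective distances by $O(b^k)$. So if $k\in J$ and $s,s'\in\Sigma_J$ are within $b^{-k}$, then $b^k(s'-s)\in D_b(Z_k(s))$.

Thus, for $k\in J$, the set $\Sigma_J$ meets at most one sixteenth of the children of any $b$-adic interval of length $b^{-k}$. Hence $|\Sigma_J|\ll16^{-|J|}$. Summing over $|J|\ge n/2$ gives the bound $O(2^{-n})$.
\end{proof}

Call two classes on $X$ \emph{aligned} if their images in $\mathbb P(H(X)^*)$ are at distance $O(1/M)$. In the appendix we deduce the following.

\begin{prop}\label{aligned}
Fix regularity parameters, a constant $C$, and a closed arc of length less than $\pi$. For almost every $X$, every $\eps>0$ and all large $T$, one can discard $\eps L^2$ classes so that no two remaining regular classes $\gamma\ne\gamma'$ with directions in the arc are aligned and satisfy $|q_\gamma-q_{\gamma'}|\le C$.
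\end{prop}

\section{Poisson statistics and gap distributions}

\subsection{Blocks and a filtration}
Fix $\eps>0$ and take $\mathcal R$ from Proposition \ref{mostregular}. For $j\in\mathbb Z$ put $t_j=t_0+j\ell^2$, and define
$$B_j=\mathcal R\cap\{t_{j-1}+10\ell\le\log S\le t_j-10\ell\},\qquad B_j^+=\{t_{j-1}\le\log S<t_j\}.$$
Let $p_j=m(B_j)$ and $p_j^+=m(B_j^+)$. By averaging, we can choose $t_0$ so that $\log S$ is within $10\ell$ of some $t_j$ only on a set of measure $O(1/\ell)$.

We retain only those $j$ with $p_j>0$ and $p_j^+\le1/\ell$. At most $c\ell$ indices fail the second condition, and their total mass tends to zero by Proposition \ref{sizes}. From now on $j$ runs over the retained indices. There are at most $T$ of them, they satisfy $t_{j-1}\ge\delta T/2$, and for large $T$
\begin{equation}\label{masses}
c-2\eps\le\sum p_j\le\sum p_j^+\le c,\qquad\sum(p_j^+)^2\le c/\ell .
\end{equation}

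It suffices to prove \eqref{goal} almost everywhere in a cube $\mathcal U\subset V^2$ that is relatively compact in a period chart. A surface in $\mathcal U$ is rescaled to area one before we evaluate $v_\gamma$ and $Y_\gamma$. We write $\E$ for normalized Lebesgue measure on $\mathcal U$. Its image in $\M$ has bounded density, so the error terms of Section 2 remain negligible. Fix a Euclidean norm $|\cdot|$ on $V$.

Cut $\mathcal U$ into cubical \emph{cells} of side $\asymp1/L$. In the cell with center $X_0$, put $H_0=H(X_0)$. Slice the cell by the affine subspaces parallel to $H_0^2$, and cut each slice by the dyadic grid of mesh
$$\rho_j\asymp L^{-1}e^{-t_j}.$$
The resulting convex sets are the atoms of a $\sigma$-algebra $\F_j$. These $\sigma$-algebras increase with $j$, and given $\F_j$ the point $X$ is uniform in its atom.

Let $\mathcal B_j$ be the set of $X$ within $\rho_{j-1}/M$ of the relative boundary of their $\F_{j-1}$-atom. It has probability $O(1/M)$.

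We need two remarks about a cell. Write $|\gamma|_0$ for the Euclidean norm of $\gamma|_{H_0}$.

First, the projection of $\eta\in H_0$ to $H(X)$ changes $\eta$ by a combination of $x$ and $y$ with coefficients $O(|\eta|/L)$. If $|v_\gamma|\asymp L$, this changes $\eta(\gamma)$ and $\|\eta\|_{Y_\gamma}$ by $O(|\eta|)$. So, up to weakening the parameters, \eqref{regular} is equivalent to
\begin{equation}\label{regular0}
|\gamma|_0\ge L^\delta\quad\text{and}\quad\|\eta\|_{Y_\gamma}\le K|\eta(\gamma)|+L^{-\delta}|\gamma|_0|\eta|\quad\text{for all }\eta\in H_0,
\end{equation}
and then $S\asymp|\gamma|_0$. Call $\gamma$ and $\gamma'$ \emph{transverse}, written $\gamma\pitchfork\gamma'$, if their restrictions to $H_0$ span lines at angle at least $1/M$. Regular classes that are not transverse are aligned.

Second, moving by $\xi\in H_0^2$ within the cell changes the area by $O(|\xi|/L)$. So on an $\F_{j-1}$-atom the rescaling to area one affects the variation of $q_\gamma\asymp L^2$ only by $O(L^{-\kappa})$.

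\subsection{Moving one saddle connection}
Let $C$ be an atom of $\F_{j-1}$. Say that $\gamma\in V^*$ is \emph{active} on $C$ if there is a point of $C$ at which $\gamma$ is a class with $u_0L^2/2\le q_\gamma\le2u_1L^2$ and $\phi_{B_j}(Y_\gamma)>0$. Let $\Theta_\gamma$ be the set of values of $\theta_\gamma$ at such points. An active class satisfies
\begin{equation}\label{activesize}
M^8e^{t_{j-1}}\le|\gamma|_0\le M^{-8}e^{t_j}.
\end{equation}
The period of $\gamma$ is defined on all of $C$, whether or not a saddle connection represents it. So are $q_\gamma$ and $\theta_\gamma$. For a small constant $\eps_0$, define on $C$
$$\chi_\gamma=\max\bigl(0,\,1-\eps_0^{-1}L^2\operatorname{dist}(\theta_\gamma,\Theta_\gamma)\bigr).$$

\begin{lem}\label{move}
Let $\gamma$ be active on $C$.
\begin{enumerate}
\item Wherever $\chi_\gamma>0$, the functional $\gamma$ is a regular class and $\phi_{B_j^+}(Y_\gamma)=1$.
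\item On each $\F_j$-atom in $C$, the functions $q_\gamma$ and $L^2\theta_\gamma$ vary by $O(1/M)$.
\item For $0\le s\le M$ there is $\xi\in H_0^2$ with $|\xi|<\rho_{j-1}/M$ such that, whenever $X$ and $X+\xi$ lie in $C$,
$$q_\gamma(X+\xi)=q_\gamma(X)+s+O(L^{-\kappa}),\qquad\theta_\gamma(X+\xi)=\theta_\gamma(X)+O(L^{-2-\kappa}).$$
If $\gamma'\pitchfork\gamma$ is also active and $0\le s'\le M$, then one $\xi$ does this simultaneously for $(\gamma,s)$ and $(\gamma',s')$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{activesize}, a difference $\xi$ of two points of $C$ satisfies
\begin{equation}\label{small}
|\xi(\gamma)|\le|\gamma|_0|\xi|\ll e^{\ell^2}/L=L^{-1+o(1)}.
\end{equation}

(1) Suppose $\chi_\gamma(X)>0$. Then $X=X_1+\xi$, where $X_1$ is a point as in the definition of an active class and $|\theta_\gamma(X)-\theta_\gamma(X_1)|<\eps_0L^{-2}$. Let $v$, $\theta$ and $Y$ be the values of $v_\gamma$, $\theta_\gamma$ and $Y_\gamma$ at $X_1$. The class $\gamma$ is regular at $X_1$.

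Write $\xi=\eta_1\otimes r_\theta e_1+\eta_2\otimes r_\theta e_2$. Then $|\eta_2(\gamma)|\ll\eps_0/L$, and $k_v^{-1}\xi=(\eta_1/|v|,\,|v|\eta_2)$. By \eqref{regular0} and \eqref{small}, this vector has norm $O(\eps_0+L^{-\delta+o(1)})$ at $Y$.

Since $Y$ lies in a fixed compact subset of $\Omega$, we can choose $\eps_0$ so that the segment from $k_v^{-1}X_1$ to $k_v^{-1}X$ stays in a small period chart in which $\gamma$ remains a class. So $\gamma$ is a class on $X$, and $Y_\gamma(X)$ is close to $Y$. The norms at these two points are comparable, so \eqref{regular0} persists. The assertion about $\phi_{B_j^+}$ now follows from \eqref{activesize}.

(2) On an $\F_j$-atom the period of $\gamma$ varies by $O(\rho_j|\gamma|_0)=O(M^{-8}L^{-1})$.

(3) Let $v$ and $q$ be the period of $\gamma$ and the value of $q_\gamma$ at a fixed point of $C$. Choose $\eta\in H_0$ with $\eta(\gamma)=1$ and $|\eta|=1/|\gamma|_0$, and put $\xi=\frac s{2q}\,\eta\otimes v$. This adds $\frac s{2q}v$ to the period of $\gamma$. By \eqref{small} that period is $v+O(L^{-1+o(1)})$ throughout $C$. The two formulas follow from the homogeneity of $Q$.

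For a transverse pair we can require in addition that $\eta(\gamma')=0$, at the cost of a factor $O(M)$ in $|\eta|$. We then add the corresponding vector for $\gamma'$. In both cases $|\xi|\ll M^{-6}\rho_{j-1}$ by \eqref{activesize}.
\end{proof}

For each $j$, summing over the classes active on the $\F_{j-1}$-atom of $X$, put
$$w_\gamma=\chi_\gamma\,w(q_\gamma-u,\theta_\gamma),\qquad A_j=\sum_\gamma w_\gamma .$$
By Lemma \ref{move}(1), a class has non-zero weight for at most one $j$.

\begin{lem}\label{conditional}
Uniformly in $j$ and $u$,
\begin{gather}
\bar wp_j-\negl\le\E[A_j\mid\F_{j-1}]\le\bar wp_j^++\negl,\label{first}\\
\E\Bigl[1_{X\notin\mathcal B_j}\sum_{\gamma\pitchfork\gamma'}w_\gamma w_{\gamma'}\Bigm|\F_{j-1}\Bigr]\le(\bar wp_j^+)^2+\negl .\label{second}
\end{gather}
\end{lem}

\begin{proof}
Let $\widetilde w(q,\theta)=M^{-1}\int_0^Mw(q+s,\theta)\,ds$, and define $\widetilde A_j$ like $A_j$ with $\widetilde w$ in place of $w$. On the relevant classes $\phi_{B_j}(Y_\gamma)\le\chi_\gamma\le\phi_{B_j^+}(Y_\gamma)$. So Lemma \ref{variance} with $R=M$ shows that $\widetilde A_j$ lies between $\bar wp_j$ and $\bar wp_j^+$, up to an error with $L^2$ norm $O(M^{-\kappa})$.

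Fix $C$, $\gamma$ and $s$. Put $w_\gamma^s=\chi_\gamma w(q_\gamma+s-u,\theta_\gamma)$, and take $\xi$ from Lemma \ref{move}(3). When $X$ and $X+\xi$ lie in $C$, we have
$$w_\gamma(X+\xi)=w_\gamma^s(X)+O(L^{-\kappa}).$$
Both $w_\gamma(X+\xi)$ and $w_\gamma^s(X)$ vanish unless $\gamma$ is counted by $N_{2M}$ at $X$ or at $X+\xi$. Translation by $\pm\xi$ preserves Lebesgue measure and maps $C\setminus\mathcal B_j$ into $C$. Integrating over $C$, averaging over $s$ and summing over $\gamma$, we obtain
$$\bigl|\E[A_j-\widetilde A_j\mid\F_{j-1}]\bigr|\ll\E\bigl[1_{\mathcal B_j}(A_j+\widetilde A_j)+L^{-\kappa}N_{2M}\bigm|\F_{j-1}\bigr].$$
Since $A_j$ and $\widetilde A_j$ are bounded in $L^2$, the right side is negligible by Cauchy--Schwarz and \eqref{NR}. This proves \eqref{first}.

The same argument with independent shifts $s$ and $s'$ bounds the left side of \eqref{second} by $\E[\widetilde A_j^{\,2}+O(L^{-\kappa})N_{2M}^2\mid\F_{j-1}]$. This proves \eqref{second}.
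\end{proof}

\subsection{The martingale}

\begin{lem}\label{azuma}
Suppose that $|\Delta_j|\ll p_j^++\negl$ and that $\Delta_j-\E[\Delta_j\mid\F_j]$ is negligible. Then $\sum_j(\Delta_j-\E[\Delta_j\mid\F_{j-1}])\to0$ almost surely as $T\to\infty$.
\end{lem}

\begin{proof}
At negligible cost we may replace $\Delta_j$ by $\E[\Delta_j\mid\F_j]$ and truncate it at $\pm O(p_j^+)$. By \eqref{masses} and Azuma's inequality, the sum then exceeds $\eps'$ in absolute value with probability at most $2\exp(-\kappa\eps'^2\ell)$. Since $\ell=(\log T)^2$, this is summable in $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove \eqref{goal}. With products over the classes in the $j$th block, write
$$\Pi_j=\prod_\gamma(1-w_\gamma)=1-A_j+R_j,\qquad P_j=\prod_{i\le j}e^{\bar wp_i}\Pi_i .$$
Then $0\le P_j\le e^{c\bar w}$, $R_j\ge0$, and
\begin{equation}\label{increment}
P_j-P_{j-1}=e^{\bar wp_j}P_{j-1}(\bar wp_j-A_j+R_j)+O(p_j^2).
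\end{equation}
We will apply Lemma \ref{azuma} to
$$\Delta_j=e^{\bar wp_j}\av\bigl[P_{j-1}(\bar wp_j-A_j)\bigr]\quad\text{and}\quad\Delta_j'=\av\sum_\gamma w_\gamma\min\Bigl(1,\sum_{\gamma'\pitchfork\gamma}w_{\gamma'}\Bigr).$$

\textbf{(Step 1: The hypotheses of Lemma \ref{azuma}.)}
Both variables are $O(p_j+\av A_j)$, and $\av A_j\ll p_j^++\negl$ by \eqref{count}.

Let $X$ and $X'$ lie in one $\F_j$-atom. By Lemma \ref{move}(2), each weight $w_\gamma$ in a block $i\le j$ differs at these points by $O(1/M)$. The weights that change are counted by $N_{C_1}(X)+N_{C_1}(X')$, for a constant $C_1$. So $\Delta_j$ and $\Delta_j'$ change by
$$O\bigl(M^{-1}\av(1+N_{C_1}(X)+N_{C_1}(X'))^2\bigr).$$
By \eqref{NR}, they differ negligibly from their conditional expectations on $\F_j$. For the same reason $P_{j-1}-\E[P_{j-1}\mid\F_{j-1}]$ has $L^2$ norm $O(1/M)$.

\textbf{(Step 2: The linear terms.)}
By the last remark and \eqref{first},
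$$|\E[\Delta_j\mid\F_{j-1}]|\ll p_j^+-p_j+\negl .$$
Lemma \ref{azuma} and \eqref{masses} give $\limsup|\sum_j\Delta_j|\ll\eps$ almost surely. Here and below, the constants multiplying $\eps$ do not depend on $\eps$.

\textbf{(Step 3: The remainders.)}
We have $0\le\Delta_j'\le\av A_j$, so $1_{\mathcal B_j}\Delta_j'$ is negligible. Then \eqref{second} gives $\E[\Delta_j'\mid\F_{j-1}]\ll(p_j^+)^2+\negl$. By Lemma \ref{azuma} and \eqref{masses}, $\sum_j\Delta_j'\to0$ almost surely.

As a function of the weights, $R_j$ has partial derivatives in $[0,1]$, and telescoping gives
$$R_j\le\sum_\gamma w_\gamma\min\Bigl(1,\sum_{\gamma'\ne\gamma}w_{\gamma'}\Bigr).$$
Set to zero the weights of the $\eps L^2$ classes discarded in Proposition \ref{aligned}. This lowers $\sum_j\av R_j$ by $O(\eps)$, because $\av w_\gamma\ll L^{-2}$. Any two remaining classes with non-zero weight in one block, for the same $u$, are transverse. Hence $\sum_j\av R_j\le O(\eps)+\sum_j\Delta_j'$.

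\textbf{(Step 4: Conclusion.)}
Sum \eqref{increment} over $j$, average over $u$, and use \eqref{masses}. Almost surely,
$$\limsup_{T\to\infty}\Bigl|\av\prod_j\Pi_j-e^{-c\bar w}\Bigr|\ll\eps .$$
The product $\prod_j\Pi_j$ differs from the product in \eqref{goal} by at most
$$\sum_\gamma w(q_\gamma-u,\theta_\gamma)\,\phi_{B}(Y_\gamma),\qquad B=\Omega\setminus\bigcup_jB_j .$$
Since $m(B)\le2\eps$, the average of this sum is $O(\eps)+\negl$ by \eqref{count}. Letting $\eps\to0$ along a sequence proves \eqref{goal}.
\end{proof}

\subsection{Gap distribution results}

\begin{proof}[Proof of Theorem \ref{lengths}]
Take $Q(v)=\frac{c\pi}2|v|^2$ and $I=(0,\pi)$, so that $c\,\varsigma(I)=1$. Averaging Lemma \ref{variance} over $u$ shows that, almost surely, the vectors with direction in any given arc have the expected density. In particular, directions near the ends of $I$ contribute little. So Theorem \ref{main} shows that $\{q_n-u\}$ converges to the Poisson process of intensity one.

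The mean number of its points in $[0,1]$ also tends to one, so this number is uniformly integrable. It dominates the number of points in $[0,1]$ whose next $k$ gaps lie in $J_1,\dots,J_k$. The mean of the latter number therefore converges to its Poisson value, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
For $0\le f\le1$ put $\mathcal P(f)=\int\prod_{v\in\Lambda_X}(1-f(v))\,d\mu$. This functional is $G$-invariant, and $|\mathcal P(f)-\mathcal P(f')|\le c\|f-f'\|_1$ by \eqref{SV}. By rotation invariance and compactness, it suffices to show that $\mathcal P(f(\cdot-Ue_1))\to e^{-c\int f}$ as $U\to\infty$, for smooth compactly supported $f$.

Choose $K$ so that $f$ is supported in $|y|<K$, and choose $Q$ equal to $x^2$ on the sector $|y|\le Kx$. On this sector put
$$f_u(x,y)=f\bigl((x^2-u)/2,\ y/x\bigr),$$
and put $f_u=0$ elsewhere. Then $\int f_u=\int f$ for large $u$. By Theorem \ref{main} and bounded convergence, the average of $\mathcal P(f_u)$ over $u\in[U,(1+\eps)U]$ tends to $e^{-c\int f}$.

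For such $u$ let $g=\operatorname{diag}(U/\sqrt u,\sqrt u/U)$. Direct substitution gives
$$\|f_u\circ g^{-1}-f(\cdot-Ue_1)\|_1\ll\eps+o(1).$$
Let $U\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slopes}]
Fix a slope $s$. The matrix $\operatorname{diag}(1/\Delta,\Delta)h_s$ maps the strip $R<x\le R+\Delta$ to the strip $R/\Delta<x\le R/\Delta+1$. A vector of slope $s'$ is sent to height $(1+o(1))R\Delta(s'-s)$. Since $R/\Delta\to\infty$, Theorem \ref{plane} shows that the points $cR\Delta(s'-s)$ converge to the Poisson process of intensity one. Their law does not depend on $s$, and their intensity converges by \eqref{SV}.

Cut $[0,1]$ into intervals of length $K/(cR\Delta)$. In each interval, count the slopes, and count the slopes whose next normalized gap lies in $J$. Use uniform integrability and the law of large numbers for the Poisson process. After division by $K$, the two counts are within $\eps(K)+o(1)$ in $L^1(\mu)$ of $1$ and $\int_Je^{-x}dx$, where $\eps(K)\to0$. Sum over the intervals and let $K\to\infty$.
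\end{proof}

\begin{proof}[Proof of Corollary \ref{holes}]
Fix $P$, $B$ and the allowed error. Among $K$ disjoint translates of $B$, a Poisson process shows the required pattern in at least one, with probability tending to one as $K\to\infty$. By Theorem \ref{plane}, the probability that $\Lambda_X$ shows the pattern somewhere is therefore one. Countably many patterns suffice.
\end{proof}

\appendix
\section{Measure computations and estimates}

\subsection{The pair measure}
By (F3), $F\mapsto\int\sum_{\gamma,\gamma'}F(v_\gamma,v_{\gamma'})\,d\mu$ is a $G$-invariant Radon measure on $(\R^2\setminus\{0\})^2$. Let $\mathcal AF$ be the density of the image of $F\,dv\,dv'$ under $\det$. Decomposing into $G$-orbits as in \cite{ACM} gives
\begin{equation}\label{pair}
\int\sum_{\gamma,\gamma'}F(v_\gamma,v_{\gamma'})\,d\mu=\int_{D\ne0}\mathcal AF(D)\,d\nu(D)+\iint F(v,sv)\,dv\,d\nu_0(s),
\end{equation}
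for Radon measures $\nu$ and $\nu_0$ on $\R\setminus\{0\}$. Let $F$ be the indicator function of $B(0,R)^2$. Then $\mathcal AF\gg R^2$ on $|D|\le R^2/4$, and the left side is $O(R^4)$. Hence
\begin{equation}\label{nu}
\nu([-D,D])\ll D\qquad(D\ge1).
\end{equation}

We also need a weighted version. Suppose $D=\det(v,v')\ne0$, where $v=v_\gamma$ and $v'=v_{\gamma'}$. Let $g$ have columns $v$ and $v'/D$, and put $Y_{\gamma,\gamma'}=(g^{-1}X,\gamma)\in\Omega$. This point is unchanged when $G$ acts on $X$. So if we weight each non-parallel pair by $\phi(Y_{\gamma,\gamma'})\phi(Y_{\gamma',\gamma})$, the expected sum over these pairs is $\int\mathcal AF\,d\nu^\phi$, for a measure $\nu^\phi\le\nu$.

We have $g=k_vn_s$ with $|s|\le|v'|/(|v||D|)$. So for admissible $\phi$,
\begin{equation}\label{swap}
|\phi(Y_{\gamma,\gamma'})-\phi(Y_\gamma)|\le\frac{|v'|L^2}{|v||D|M}.
\end{equation}

\subsection{Proof of Lemma \ref{variance}}
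The mean is given by \eqref{SV}. By a partition of unity we may assume that $k$ is supported in a short arc. Put
$$f(v)=k(Q(v)-u,\arg v),\qquad F(v,v')=f(v)f(v'),\qquad\bar\phi=\int\phi\,dm .$$
Let $\eps=M^{-\kappa}$, with $\kappa$ small.

Let $\hat v(\theta)$ be the vector of direction $\theta$ with $Q=1$. Then $\det(v,v')=\sqrt{qq'}\det(\hat v(\theta),\hat v(\theta'))$, and the last factor has non-zero derivative in $\theta'$ near the diagonal. Therefore
$$\mathcal AF(D)=L^{-2}\,\Xi(D/L^2),$$
where $\Xi$ has bounded support, bounded $C^1$ norm, and integral $(\int f)^2$.

We compute the second moment from \eqref{pair}. Parallel pairs contribute $O(\|f\|_\infty\int f)=O(1/R)$. Pairs with $0<|D|\le2\eps L^2$ contribute $O(\eps)$ by \eqref{nu}. For the other pairs, \eqref{swap} lets us use the invariant weights at a cost $O(1/(\eps M))$. So it remains to prove
\begin{equation}\label{remains}
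L^{-2}\int\Xi(D/L^2)\,d\nu^\phi(D)=\bar\phi^{\,2}\int\Xi+O(\eps).
\end{equation}

Let $\psi\ge0$ be smooth with integral one, supported within $\eps/10$ of $e_1$, with $|\psi|,|\nabla\psi|\ll\eps^{-3}$. Put $e^{2\tau}=M^{1/2}$. For $\eps\le|b|\ll1$, let $R_0^2=|b|L^2e^{-2\tau}$ and $f_1(v)=R_0^{-2}\psi(v/R_0)$. Let $f_2$ be the rotation of $f_1$ by $\pm\pi/2$, with the sign of $b$. Put
$$F_i(X)=\sum_\gamma f_i(v_\gamma)\phi(Y_\gamma).$$
Rotating $X$ does not change $Y_\gamma$. So (F3) gives $\|F_i\|_2+\|\partial_\theta F_i\|_2\ll\eps^{-3}$, and (F2) gives
$$\int F_1(a_{-\tau}X)F_2(a_\tau X)\,d\mu=\bar\phi^{\,2}+O(\eps^{-6}M^{-\kappa_0/2}).$$

The left side is a sum over pairs with kernel $F'(v,v')=f_1(a_{-\tau}v)f_2(a_\tau v')$. We have
$$\mathcal AF'(D)=\frac1{|b|L^2}\,\vartheta\Bigl(\frac D{bL^2}\Bigr),$$
where $\vartheta$ is a probability density on $[1-\eps,1+\eps]$ that does not depend on $b$. Apply \eqref{swap} on the surfaces $a_{-\tau}X$ and $a_\tau X$, where the ratio of the two lengths is $O(e^{2\tau})$. It shows that the weights differ from the invariant ones by $O(\eps^{-1}M^{-1/2})$. For $\kappa$ small we conclude that
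$$\int\frac1{|b|L^2}\,\vartheta\Bigl(\frac D{bL^2}\Bigr)d\nu^\phi(D)=\bar\phi^{\,2}+O(\eps).$$

Multiply by $\Xi(b)$ and integrate over $|b|\ge\eps$. The resulting integrand is $L^{-2}(\Xi(D/L^2)+O(\eps))$ for $|D|\ge2\eps L^2$. It is $O(L^{-2})$ for smaller $|D|$, and vanishes unless $|D|\ll L^2$. Now \eqref{nu} gives \eqref{remains}. \qed

\subsection{Proof of Proposition \ref{aligned}}
Let $\kappa$ be as in Lemma \ref{frostman}, and put $\eps_1=M^{-\kappa/4}$. We treat the pairs with $|q_\gamma-q_{\gamma'}|\le C$ according to their determinant $D$.

\textbf{(Case 1: $D=0$.)}
The two vectors have ratio $1+O(L^{-2})$. Let $B(\eps')\subset\Omega$ be the set where another class has holonomy $se_1$ with $|s-1|<\eps'$. It is $n_s$-invariant, and $m(B(\eps'))\to0$ as $\eps'\to0$. By \eqref{count}, the classes in such pairs number $o(L^2)$ almost surely. We discard them.

\textbf{(Case 2: $0<|D|\le\eps_1L^2$.)}
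Write $v'=k_v(s,D)$, so that $dv'=ds\,dD$. Where $Q(v')$ is near $Q(v)$, its derivative in $s$ has size $\asymp L^2$. So the indicator function $F$ of these pairs has $\mathcal AF\ll1$. By \eqref{nu} their expected number is $O(\eps_1L^2)$. Hence their number is almost surely $o(L^2)$, and we discard them.

\textbf{(Case 3: $|D|>\eps_1L^2$.)}
Fix a typical $X$ and take $\Theta$ from Lemma \ref{frostman}. By Egorov's theorem, after shrinking $\Theta$ slightly, the Oseledets asymptotics along $a_{-t}r_{-\theta}X$ are uniform in $\theta\in\Theta$.

Attach to each regular class the arc of radius $L^{-2}$ about $\theta_\gamma$. For $\theta$ in this arc, $a_{-T}r_{-\theta}X$ differs from $Y_\gamma$ by a bounded element of $G$. It thus lies in a fixed compact set, and $\gamma$ has bounded length on it. So the arcs have bounded overlap, and there are $O(L^2)$ regular classes. Discard those whose arc is less than half in $\Theta$. There are $O(|\Theta^c|L^2)$ of them, and $|\Theta^c|$ is as small as we like.

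Let $\gamma$ be a remaining class, let $\theta\in\Theta$ lie in its arc, and let $\beta\in E_X(r_\theta e_1)$. The Oseledets asymptotics give
$$\|\beta\|_{Y_\gamma}\le L^{-\lambda+o(1)}\|\beta\|_X\qquad\text{and}\qquad\|\gamma\|_X\le L^{\lambda+o(1)}.$$
So for $\eta\in H$ with $\eta(\gamma)=0$, \eqref{regular} gives $|\beta(\eta)|\le L^{-\delta+o(1)}\|\beta\|_X\|\eta\|_X$. Hence $\gamma$ is within $L^{-\delta/2}$ of $E_X(r_\theta e_1)$ in $\mathbb P(H^*)$. By Lemma \ref{frostman} and bounded overlap, each remaining class is aligned with $O(L^2M^{-\kappa})$ others. So there are $O(L^4M^{-\kappa})$ remaining aligned pairs.

Now replace $X$ by $gX$, with $g$ random in a compact neighborhood of the identity. Regularity and alignment on $gX$ imply the same on $X$, with weaker constants, and $D$ is unchanged. Consider
$$\Phi(g)=\log Q(gv)-\log Q(gv').$$
Let $l_v$ be the differential of $\log Q$ at $v$, so that $l_v(v)=2$. The differential of $\Phi$ at the identity is represented by the traceless matrix $v\otimes l_v-v'\otimes l_{v'}$. This matrix sends $v$ to $2v-l_{v'}(v)v'$, so its norm is $\gg|\sin\angle(v,v')|\gg\eps_1$. The same bound holds at every $g$ in the neighborhood, and the second derivatives of $\Phi$ are bounded.

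Covering the neighborhood by balls of radius $\asymp\eps_1$, we see that $|\Phi|\ll L^{-2}$ with probability $O(L^{-2}\eps_1^{-2})$. The expected number of remaining aligned pairs with $|Q(gv)-Q(gv')|\le C$ is therefore $O(L^2M^{-\kappa/2})$. By Borel--Cantelli their number is $o(L^2)$ for almost every $g$, and we discard them too.

This treats Case 3 for almost every $gX$. By Fubini's theorem and the invariance of $\mu$, it does so for almost every surface. \qed

\end{document}
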